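\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{Rem}{Remark}
\newtheorem{Exa}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\mathbf k}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\newcommand{\dvector}[1]{\left(\begin{matrix}#1\end{matrix}\right)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Finite type tori are dense in the $3$-sphere and the $4$-sphere}
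\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that conformally immersed tori of finite spectral genus are $C^\infty$-dense, within every fixed conformal class, among all tori in the $3$-sphere and among all tori with trivial normal bundle in the $4$-sphere. The proof reduces the Dirac operator of an arbitrary torus, at each high frequency, to the $2\times2$ matrix of an equivariant model. For non-isothermic tori in $3$-space the approximation works in compact families.
\end{abstract}
\maketitle

\section{Introduction}

We study conformally immersed tori in $S^3$, and those in $S^4$ whose normal bundle is trivial. Such a torus has a spectral curve, which parametrizes the Floquet multipliers of a Dirac operator, see \cite{T1}, \cite{GS} and \cite{BLPP}. In general this Riemann surface has infinitely many handles. If its genus is finite, the torus is said to be of finite type, and by \cite{BLPP} and \cite{BoPP} it is obtained from a linear flow on the Jacobian of a compact curve. The best known examples solve an elliptic equation: tori of constant mean curvature \cite{PS}, \cite{Hi} and, more generally, constrained Willmore tori \cite{B}. These are very special surfaces. To know how much of surface theory the algebraic construction reaches, one has to decide whether every torus is a limit of tori of finite type. To our knowledge this density problem has remained open.\\

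Its analogue for curves is solved. Closed finite gap curves are dense in $\R^3$ by Grinevich \cite{Gr}, and in $\R^3$ and $S^3$ by Klein and Kilian \cite{KK}. In two variables Krichever \cite{Kr} approximated periodic Schr\"odinger potentials by finite gap potentials, and Schmidt's manuscript \cite{S} studies finite genus approximation for the Fermi curves of Dirac operators. But a perturbed potential does not in general belong to a closed surface, and the closing conditions degenerate at isothermic tori. We show that the density problem has a positive answer in both dimensions, in the $C^\infty$ topology, without any assumption of symmetry or genericity and without changing the conformal type.\\

Our approach has a parallel in Heller's work \cite{H} on equivariant tori. There the potential depends on one variable, a Fourier ansatz turns the Dirac operator into a holomorphic family of $2\times2$ systems, and the spectral curve is a double covering whose branch points determine the genus. For a general torus we make such an ansatz at each high frequency separately. Up to an error which is smoother than the potential, the result is the matrix of an equivariant model. Correcting Fourier coefficients by a $2\times 2$ reduction is a known method for closing the gaps of Hill's operator, see \cite{KM}, \cite{DM} and in particular P\"oschel \cite{Po}. What we add is the estimate in two variables and the way to close the handles while the surface stays closed.\\

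In the second section we look at the space of conformal immersions of a given torus. We show that its regular points accumulate at every smooth immersion, and that at a regular point all but finitely many Fourier coefficients of the potential can be varied freely. The third section recalls the spectral curve and computes the equivariant model.\\

In the last section we attach to every high frequency $c$ a complex number $\beta_c$. A torus is of finite type if and only if all but finitely many of these numbers vanish. We then deform the immersion so that they do. This proves the density of finite type tori (Theorem \ref{dense}) and its version for families (Theorem \ref{families}).

\section{Conformal Tori in the $3$-Sphere and the $4$-Sphere}

We fix a Riemann surface $T^2=\C/\Gamma$ with coordinate $z=x+iy$. After stereographic projection from a point not on the surface, a torus in $S^3$ or $S^4$ is a map $f:T^2\to E$, where $E=\Im\H$ or $E=\H$. In the second case we always assume that the normal bundle is trivial. We fix an integer $s\ge3$ and denote by $\mathcal C$ the set of all such conformal immersions of Sobolev class $H^{s+2}$.

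\subsection{The Space of Conformal Immersions}
In this subsection $E$ is just a Euclidean vector space, and $\la\,,\ra$ is the complex bilinear extension of its metric. An immersion is conformal if and only if it is a zero of
$$\Phi:H^{s+2}(T^2,E)\to H^{s+1}(T^2,\C),\qquad \Phi(f)=\la f_z,f_z\ra .$$

\begin{Def}
An immersion $f\in\mathcal C$ is called regular if $d\Phi_f$ is surjective. It is called isothermic if there is a $\mu\in S^1$ with $\Re(\mu f_{zz}^\perp)\equiv0$, where $\perp$ denotes the normal part.
\end{Def}

\noindent
The regular immersions form a Hilbert manifold with tangent spaces $\ker d\Phi_f$. The following lemma is known, see \cite{BoPetP}. We need the formula in its proof.

\begin{Lem}\label{regular}
A smooth $f\in\mathcal C$ is regular if and only if it is not isothermic. In the isothermic case the image of $d\Phi_f$ has real codimension one.
\end{Lem}
\begin{proof}
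Let $e=\la f_z,f_{\bar z}\ra$ and write a variation as $X=\xi f_z+\bar\xi f_{\bar z}+Y$ with $Y$ normal. Then
\begin{equation}\label{lin}
\frac1{2e}\,d\Phi_f(X)=\bar\xi_z-\frac1e\la f_{zz},Y\ra .
\end{equation}
The term $\bar\xi_z$ runs through all functions of mean zero. Hence (\ref{lin}) runs through all functions whose integral lies in the real subspace
$$W=\Big\{\int e^{-1}\la f_{zz},Y\ra\,dxdy\ \Big|\ Y\text{ normal}\Big\}\subset\C .$$
We have $W\ne\C$ exactly if $f$ is isothermic, and $W\neq0$ because a torus is not totally umbilic.
\end{proof}

At isothermic tori we use the second variation of the conformal structure. The idea of doing so is due to Kuwert and Sch\"atzle \cite{KS}.

\begin{Pro}\label{generic}
Every smooth $f\in\mathcal C$ is an $H^{s+2}$-limit of regular elements of $\mathcal C$.
\end{Pro}
\begin{proof}
We may assume that $f$ is isothermic, and we keep $e$ and $\mu$ fixed. The real constant multiples of $\bar\mu$ form a complement to the image of (\ref{lin}). Therefore the maps $g$ for which $\Phi(g)/e$ is such a constant form a manifold $\mathcal N$ near $f$, with tangent space $\ker d\Phi_f$ at $f$. The conformal immersions are the zeros on $\mathcal N$ of
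$$\theta(g)=\Re\int\mu\,e^{-1}\Phi(g)\,dxdy,$$
and such a zero is regular if $d(\theta|_{\mathcal N})\ne0$ there. Since $\theta$ is a quadratic polynomial which vanishes to first order at $f$, we have
$$\theta(f+X)=Q(X):=\Re\int\mu\,e^{-1}\la X_z,X_z\ra\,dxdy .$$

We claim that $Q$ is indefinite on $\ker d\Phi_f$. Let $n\not\equiv0$ be a smooth normal field, let $\ell\ne0$ be a real linear form on $\C$ with $\ell(\Gamma)\subset2\pi\Z$, and put $Y_j=j^{-1}\cos(j\ell)\,n$ for positive integers $j$. By (\ref{lin}) the function $d\Phi_f(Y_j)$ is $O(1/j)$ in $L^2$. Adding to $Y_j$ a multiple $O(1/j)$ of a fixed normal field, we make the integral of (\ref{lin}) vanish. Solving then for $\xi$ we obtain a smooth $X_j\in\ker d\Phi_f$ with $X_j-Y_j\to0$ in $H^1$. Thus
$$Q(X_j)\to\tfrac12\Re(\mu\ell_z^2)\int e^{-1}|n|^2\,dxdy .$$
The directions of the admissible $\ell$ are dense, so both signs occur.

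Now choose a surface in $\mathcal N$ through $f$ on whose tangent plane $Q$ takes both signs. On this surface $f$ is a non-degenerate saddle point of $\theta$. By the Morse lemma the zero set of $\theta$ consists of two curves crossing at $f$, and $d\theta\ne0$ at their other points.
\end{proof}

\subsection{The Potential of a Conformal Immersion}
We now identify $\C$ with the span of $1$ and $\ii$ in $\H$. For quaternionic functions we put $\dbar\psi=\frac12(\psi_x+\ii\psi_y)$. Let $\mathcal H$ be the space of functions of class $H^s$ on $T^2$ which are real valued if $E=\Im\H$ and complex valued if $E=\H$. The next lemma is the Weierstrass representation, see \cite{T2}, in the gauge we need.

\begin{Lem}\label{weier}
For $f\in\mathcal C$ there are nowhere vanishing functions $\varphi,\psi:\C\to\H$ of class $H^{s+1}$, a constant $\alpha\in\C$ and a function $q\in\mathcal H$ such that
\begin{equation}\label{W}
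df=\varphi\,dz\,\psi,\qquad \dbar\psi=U\psi,\qquad \varphi_y-\varphi_x\ii=2\varphi\,\ii\,U,\qquad U=\alpha+q\jj .
\end{equation}
For $E=\H$ the functions $\varphi$ and $\psi$ are periodic. For $E=\Im\H$ the function $\psi$ is periodic up to sign, $\varphi=\bar\psi\kk$ and $\alpha=0$. Near a regular immersion these data can be chosen to depend smoothly on $f$.
\end{Lem}
\begin{proof}
Suppose that $df=\varphi\,dz\,\psi$ and define $U=(\dbar\psi)\psi^{-1}$. Then the equation for $\varphi$ just says that $df$ is closed.

Let $E=\Im\H$. The equations $f_x=\bar\psi\kk\psi$ and $f_y=\bar\psi\kk\ii\psi$ determine $\psi$ up to sign, as a smooth function of the conformal frame $(f_x,f_y)$. For $\varphi=\bar\psi\kk$ the equation for $\varphi$ becomes $-\bar U\jj=\jj U$. This means that $U=q\jj$ with $q$ real.

Let $E=\H$. The map $S=f_x^{-1}f_y$ satisfies $S^2=-1$. Up to sign it is one of the two Gauss maps of $f$. It has degree zero, since the tangent bundle and the normal bundle are trivial, see \cite{BuFLPP}. So there is a periodic nowhere vanishing $\tilde\psi$ with $\tilde\psi S=\ii\tilde\psi$. Write $(\dbar\tilde\psi)\tilde\psi^{-1}=U_1+U_2\jj$ with complex $U_1$ and $U_2$, let $\alpha$ be the mean of $U_1$, and solve $\dbar\sigma=\alpha-U_1$. Then $\psi=e^\sigma\tilde\psi$ and $\varphi=f_x\psi^{-1}$ satisfy (\ref{W}). If $\psi_0$ belongs to $f_0$ and $f$ is near $f_0$, we take $\tilde\psi=\frac12(\psi_0-\ii\psi_0S)$. We fix the additive constant in $\sigma$ by requiring that the complex part of $\psi\psi_0^{-1}$ has mean $1$. All these operations are smooth.
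\end{proof}

\noindent
We call $q=q(f)$ the potential of $f$. For $E=\Im\H$ it is defined on all of $\mathcal C$ and equals $\frac12H|f_x|$ up to sign. We use it in place of the conformal Hopf differential of \cite{H} because it is not restricted by a Codazzi equation.

\begin{Pro}\label{free}
Let $f\in\mathcal C$ be regular. Then there are a closed subspace $Z\subset\mathcal H$ of finite codimension and a bounded real linear map $A:Z\to T_f\mathcal C$ with $dq_f\circ A=\mathrm{id}_Z$.
\end{Pro}
\begin{proof}
Given $\dot q\in\mathcal H$, consider the linearized equations
$$\dbar\dot\psi-U\dot\psi=\dot q\jj\psi,\qquad \dot\varphi_y-\dot\varphi_x\ii-2\dot\varphi\,\ii\,U=2\varphi\,\ii\,\dot q\jj ,$$
where $\dot\psi$ and $\dot\varphi$ have the same periodicity as $\psi$ and $\varphi$. The left hand sides are Fredholm operators from $H^{s+1}$ to $H^s$. For $\dot q$ in a closed subspace of finite codimension there are thus solutions which depend linearly and boundedly on $\dot q$. If $E=\Im\H$ we take $\dot\varphi=\overline{\dot\psi}\,\kk$, which solves the second equation because $\dot q$ is real. The $E$-valued $1$-form
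$$\omega=\dot\varphi\,dz\,\psi+\varphi\,dz\,\dot\psi$$
is closed. Let $Z$ be the subspace on which its periods vanish and, for $E=\H$, on which moreover the complex part of $\dot\psi\psi^{-1}$ has mean zero. For $\dot q\in Z$ let $X=A\dot q$ be the primitive of $\omega$ with mean zero. Every form of the shape $\varphi\,dz\,\psi$ is pointwise conformal, hence $d\Phi_f(X)=0$.

Let $\varphi',\psi',\alpha',q'$ be the derivatives of the data of Lemma \ref{weier} in the direction $X$. Both $(\varphi',\psi')$ and $(\dot\varphi,\dot\psi)$ give the form $\omega$. It follows that $\psi'-\dot\psi=\sigma\psi$ and $\varphi'-\dot\varphi=-\varphi\sigma$ with a complex function $\sigma$. For $E=\Im\H$ the relation $\varphi=\bar\psi\kk$ forces $\sigma=0$. For $E=\H$ the equations for $\psi'$ and $\dot\psi$ give $\dbar\sigma=\alpha'$. So $\sigma$ is constant, and it vanishes by the normalization. In both cases $\psi'=\dot\psi$ and therefore $q'=\dot q$.
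\end{proof}

\section{Spectral Curves and the Equivariant Model}

We follow \cite{BLPP}. Let $V/L$ be the quaternionic holomorphic line bundle of a smooth $f\in\mathcal C$. In the trivialization given by the affine chart, its holomorphic sections are the functions $\lambda:\C\to\H$ with
\begin{equation}\label{hol}
\lambda_y=f_yf_x^{-1}\lambda_x .
\end{equation}

\begin{Def}
Let $\Spec(f)\subset\operatorname{Hom}(\Gamma,\C_*)$ be the set of all $h$ for which (\ref{hol}) has a solution $\lambda\not\equiv0$ with $\lambda(z+\gamma)=\lambda(z)h_\gamma$ for all $\gamma\in\Gamma$. The normalization of this analytic curve is the spectral curve of $f$. If its genus is finite, $f$ is said to be of finite type.
\end{Def}

\noindent
The spectral curve is M\"obius invariant, so the choice of the stereographic projection does not matter.

Let $\Lambda$ be the lattice of all $c\in\C$ for which $e_c=\exp(c\bar z-\bar cz)$ is $\Gamma$-periodic. Then $\dbar e_c=ce_c$ and $\partial e_c=-\bar ce_c$, and we write $q=\sum\hat q(c)e_c$. Assigning to $(a,b)$ the multiplier of $e^{az+b\bar z}$ identifies $\operatorname{Hom}(\Gamma,\C_*)$ with the quotient of $\C^2$ by the translations
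\begin{equation}\label{transl}
(a,b)\mapsto(a-\bar c,\,b+c),\qquad c\in\Lambda .
\end{equation}
We denote by $\Spec(q)$ the image in this quotient of the set of all $(a,b)$ for which
$$D(a,b)=\dvector{\dbar+b&q\\-\bar q&\partial+a}$$
has a non-trivial kernel on periodic functions. The following relation between the two spectra is known, compare \cite{GS} and \cite{BLPP}.

\begin{Lem}\label{same}
$\Spec(f)$ is a translate of $\Spec(q(f))$.
\end{Lem}
\begin{proof}
Equation (\ref{hol}) says that $d\lambda=df\,\nu$ for a function $\nu$, which then satisfies $df\wedge d\nu=0$. If $\lambda\not\equiv0$ has multiplier $h\ne1$, then $\nu\not\equiv0$ has the same multiplier. Conversely, let $\nu\not\equiv0$ solve $df\wedge d\nu=0$ with multiplier $h\ne1$. A primitive $\lambda$ of $df\,\nu$ satisfies $\lambda(z+\gamma)=\lambda(z)h_\gamma+C_\gamma$. Since $\Gamma$ is abelian, $C_\gamma=C(h_\gamma-1)$ for some $C\in\H$, and $\lambda+C$ has multiplier $h$. The multiplier $h=1$ occurs for both equations, as they are solved by constants.

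Put $w=\psi\nu=w_1+\jj w_2$ with complex $w_1$ and $w_2$. By (\ref{W}) the form $df\,\nu=\varphi\,dz\,w$ is closed if and only if $\dbar w=Uw$, that is
$$\dbar w_1=\alpha w_1-qw_2,\qquad\partial w_2=\bar\alpha w_2+\bar qw_1 .$$
The ansatz $w_j=u_j\,e^{(a+\bar\alpha)z+(b+\alpha)\bar z}$ turns this into $D(a,b)u=0$. The multipliers of $w$ and $\nu$ differ by the fixed signs of $\psi$.
\end{proof}

\noindent
The map $(u_1,u_2)\mapsto(\bar u_2,-\bar u_1)$ shows that $\Spec(q)$ is invariant under the involution $\rho(a,b)=(\bar b,\bar a)$. For $q=0$ the spectrum consists of the two lines $b=0$ and $a=0$. Modulo (\ref{transl}) they cross at the points $(-\bar c,0)$, $c\in\Lambda$.

\begin{Exa}\label{model}
Let $q=\beta e_c$ with $\beta\in\C$. This potential is invariant under a $1$-parameter group of translations, as in \cite{H}. On functions for which $u_1$ and $e_cu_2$ are constant, $D(a,b)$ acts by the matrix
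$$\dvector{b&\beta\\-\bar\beta&t},\qquad t=a+\bar c .$$
With $\xi=b+t$ and $\zeta=b-t$ its determinant vanishes on the curve $\xi^2=\zeta^2-4|\beta|^2$. This is a double covering of the $\zeta$-plane. For $\beta\ne0$ it has two branch points, and the crossing at $(-\bar c,0)$ has opened to a handle.
\end{Exa}

\section{Reduction to the Equivariant Model}

We are going to see that Example \ref{model} describes every spectral curve near every distant crossing. This leads to our main result.

\begin{The}\label{dense}
Let $f$ be a smooth conformal immersion of $T^2$ into $S^3$, or into $S^4$ with trivial normal bundle. Then $f$ is the $C^\infty$-limit of smooth conformal immersions of finite type of the same Riemann surface $T^2$ into the same sphere. If $f$ is neither isothermic nor constrained Willmore, they can be chosen to have the same Willmore energy as $f$.
\end{The}

\subsection{The Reduced Matrix}
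Let $F$ be the closed Voronoi cell of $0$ in $\Lambda$, and let $\Omega$ be the set of all $(b,t)$ for which $b$ and $\bar t$ lie in the interior of $\frac32F$. On $\Omega$ we have
\begin{equation}\label{voronoi}
|k+b|\ge\tfrac14|k|,\qquad|t-\bar k|\ge\tfrac14|k|\qquad\text{for all }k\in\Lambda .
\end{equation}
To have holomorphic dependence on the potential we replace $-\bar q$ by an independent function $p$. Multiplying the second component by $e_c$ conjugates $D(t-\bar c,b)$ to
$$D_c(b,t)=\dvector{\dbar+b&0\\0&\partial+t}+V,\qquad V=\dvector{0&qe_{-c}\\pe_c&0}.$$
We write $\la k\ra=1+|k|$. The space $\ell^2_\sigma$ consists of the sequences on $\Lambda$ which are square summable after multiplication by $\la k\ra^\sigma$.

\begin{Pro}\label{reduction}
Let $s\ge3$ and $R_0>0$. There are constants $N_0$ and $C$ such that for all complex functions $p,q$ of $H^s$-norm less than $R_0$, all $|c|\ge N_0$ and all $(b,t)\in\Omega$ there is a matrix
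$$M_c(b,t)=\dvector{b&\hat q(c)\\\hat p(-c)&t}+\dvector{\epsilon_{11}&\epsilon_{12}\\\epsilon_{21}&\epsilon_{22}}$$
with the following properties.
\begin{itemize}
\item It is holomorphic in $(b,t,p,q)$, and it is singular if and only if $D_c(b,t)$ has a non-trivial kernel.
\item $|\epsilon_{11}|+|\epsilon_{22}|\le C/|c|$.
\item $|\epsilon_{12}|+|\epsilon_{21}|\le r(c)$, where the sequence $r$ does not depend on $(b,t)$ and has norm at most $C$ in $\ell^2_{s+1}$.
\end{itemize}
\end{Pro}
\begin{proof}
All constants depend only on $s$, $R_0$ and $\Lambda$. Put
$$m(k)=|\hat q(k)|+|\hat q(-k)|+|\hat p(k)|+|\hat p(-k)|,\qquad m_\sigma(k)=\la k\ra^\sigma m(k).$$
Then $m_s$ is bounded in $\ell^2$, and $m_1$ is bounded in $\ell^1$ because $s>2$. Let $P$ be the projection to the constant functions. Let $G$ be zero on constants and the inverse of $\diag(\dbar+b,\partial+t)$ on functions of mean zero. By (\ref{voronoi}) it multiplies the $k$-th Fourier coefficient by a number of modulus at most $C/\la k\ra$.

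The matrix entries of $V$ between the frequency $k$ of the first component and the frequency $l$ of the second are bounded by $m(k-l+c)$. As $\la c\ra\le\la k\ra\la l\ra\la k-l+c\ra$, the corresponding entries of $GVG$ are bounded by
\begin{equation}\label{GVG}
C\,\la c\ra^{-1}m_1(k-l+c).
\end{equation}
So $GVG$ and $(GV)^2$ have norm at most $C/|c|$ on $L^2$, and $1+GV$ is invertible for large $|c|$. The equation $(1-P)D_cu=0$ is equivalent to $u=(1+GV)^{-1}Pu$. The remaining equation $PD_cu=0$ then reads $M_cPu=0$, where
\begin{equation}\label{series}
M_c=\diag(b,t)+\sum_{n\ge0}(-1)^nPV(GV)^nP .
\end{equation}
The series converges uniformly, which gives the first property. The term $n=0$ yields the entries $\hat q(c)$ and $\hat p(-c)$.

The terms with $n$ odd are diagonal. For $n=1$ their entries are at most
$$C\sum_l\la l\ra^{-1}m(c-l)^2\le C\la c\ra^{-1}\sum_l\la c-l\ra\,m(c-l)^2\le C/|c| .$$
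The higher terms contain the factor $GVG$, and their sum is $O(1/|c|)$ as well.

The terms with $n=2j$ are off-diagonal and have the form $PV(GVG)V\cdots(GVG)VP$. The frequencies of the $2j+1$ potentials in such a term add up to $\pm c$. By (\ref{GVG}) the entries are bounded by
$$C^j\la c\ra^{-j}\,(m_1*\dots*m_1)(c),$$
with $2j+1$ factors in the convolution. Now $m_1$ is bounded in $\ell^2_{s-1}$, which is a convolution algebra since $s-1>1$. On $|c|\ge N_0$ the sum over $j\ge2$ thus has $\ell^2_{s+1}$-norm at most $\sum_{j\ge2}C^jN_0^{2-j}$. This is finite for $N_0$ large.

For $j=1$ we need a better bound. The entries are at most
$$C\sum_{k,l}\frac{m(n_1)\,m(n_2)\,m(n_3)}{\la k\ra\la l\ra},\qquad n_1=c-l,\quad n_2=l-k-c,\quad n_3=k+c ,$$
and $(n_1,n_2,n_3)$ runs through all triples with sum $c$. From $c=n_1+l=l-k-n_2=n_3-k$ we get $\la c\ra\le\la k\ra\la l\ra\min_i\la n_i\ra$. Moreover $\la c\ra\le3\max_i\la n_i\ra$. Hence $\la c\ra^{s+1}$ times the sum is at most $C\,(m_s*m_1*m_1)(c)$, and this sequence is bounded in $\ell^2$ by Young's inequality.
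\end{proof}

\subsection{The Handle Coefficients}
Fix $\eta>0$ such that $F$ contains the disc of radius $4\eta$ around $0$. By Proposition \ref{reduction} and Cauchy's estimate, $M_c-\diag(b,t)$ and its derivatives are $O(1/|c|)$ on the bidisc $|b|,|t|\le3\eta$. After increasing $N_0$ the map $(b,t)\mapsto-(\epsilon_{11},\epsilon_{22})$ is a contraction of this bidisc. Thus the bidisc contains exactly one point $(b_c,t_c)$ where both diagonal entries of $M_c$ vanish. This point is $O(1/|c|)$ and depends holomorphically on $(p,q)$.

\begin{Def}
The upper right entry $\beta_c$ of $M_c(b_c,t_c)$ is called the handle coefficient at the frequency $c$.
\end{Def}

\noindent
The number $\beta_c$ does not depend on the choice of $s$ and $R_0$. For $N\ge N_0$ put
$$R_N=\sum_{|c|>N}\big(\beta_c-\hat q(c)\big)e_c .$$
This is a function in $H^{s+1}$ of norm at most $C$. As a map with values in $H^s$ it is bounded by $C/N$ and has holomorphic coefficients, so it is holomorphic in $(p,q)$. On the ball of radius $R_0/2$, Cauchy's estimate gives
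\begin{equation}\label{small}
\|R_N\|_{H^s}+\|dR_N\|\le C/N .
\end{equation}
From now on $p=-\bar q$ again.

\begin{Lem}\label{symmetry}
We have $t_c=\bar b_c$ and
$$M_c(b_c,t_c)=\dvector{0&\beta_c\\-\bar\beta_c&0}.$$
If $q$ is real, then $\beta_{-c}=\bar\beta_c$, so that $R_N$ is real.
\end{Lem}
\begin{proof}
With $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ we have $J\,\overline{D_c(b,t)}\,J^{-1}=D_c(\bar t,\bar b)$. By (\ref{series}) this implies
\begin{equation}\label{real}
J\,\overline{M_c(b,t)}\,J^{-1}=M_c(\bar t,\bar b),
\end{equation}
and the first claim follows from the uniqueness of $(b_c,t_c)$. If $q$ is real, the formal transpose of $D_c(b,t)$ is $-D_{-c}(-b,-t)$. Hence $M_{-c}(-b,-t)=-M_c(b,t)^T$, which gives the second claim.
\end{proof}

That a spectral curve looks at infinity like two planes joined by handles or double points is shown in \cite{BoPP}. We derive this picture from the reduced matrix, since we have to know which of the two cases occurs.

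\begin{Pro}\label{criterion}
The normalization of $\Spec(q)$ has finite genus if and only if $\beta_c=0$ for all but finitely many $c$.
\end{Pro}
\begin{proof}
Modulo (\ref{transl}) every point of $\C^2$ has the form $(t-\bar c,b)$ with $b,\bar t\in F$. Bounded values of $c$ give a compact set, so we only consider large $|c|$. Then
\begin{equation}\label{det}
\det M_c=bt+O(1/|c|)\qquad\text{on }\Omega .
\end{equation}
If $|t|>\eta/2$, Rouch\'e's theorem gives exactly one zero with $|b|<\eta/4$, and it satisfies $b=O(1/|c|)$. These zeros form the graph $\Sigma_+$ of a holomorphic function $b(a)$ over the connected planar domain
$$\{a\in\C\ |\ |a|>R,\ \operatorname{dist}(\bar a,\Lambda)>\eta/2\},$$
for $R$ large. The graph $\Sigma_+$ and its image $\Sigma_-=\rho(\Sigma_+)$ are embedded and disjoint in the quotient by (\ref{transl}). In the coordinates $(b,t)$ the involution $\rho$ is $(b,t)\mapsto(\bar t,\bar b)$. Thus by (\ref{det}) every zero which lies on neither graph has $|b|,|t|\le\eta/2$ and is contained in the box
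$$\Delta_c=\{|\xi|\le2\eta,\ |\zeta|\le\eta\},\qquad\xi=b+t,\quad\zeta=b-t .$$

For each $|\zeta|\le\eta$ the function $4\det M_c=\xi^2-\zeta^2+O(1/|c|)$ has two zeros in $|\xi|<2\eta$. By the Weierstrass preparation theorem it is a non-vanishing multiple of
$$(\xi-\xi_0(\zeta))^2-d(\zeta).$$
On $|\zeta|=\eta$ the discriminant $d$ is close to $\zeta^2$, so it has two zeros in the disc, counted with multiplicity. As in Example \ref{model}, the curve in $\Delta_c$ is therefore a double covering of a disc. One of its boundary circles lies on $\Sigma_+$ and the other one on $\Sigma_-$. If the zeros of $d$ are distinct, it is an annulus. If they coincide, its normalization consists of two discs. The second case occurs if and only if $\det M_c$ vanishes at one of its critical points in $\Delta_c$.

The gradient of $\det M_c$ is $C^1$-close to $(t,b)$, so there is exactly one critical point. By (\ref{real}) it satisfies $t=\bar b$, and there $M_c$ has the form $\left(\begin{smallmatrix}v&w\\-\bar w&\bar v\end{smallmatrix}\right)$ with determinant $|v|^2+|w|^2$. If this is zero, the point is $(b_c,t_c)$ and $\beta_c=0$. Conversely, if $\beta_c=0$, then $M_c(b_c,t_c)=0$ by Lemma \ref{symmetry}, and $\det M_c$ vanishes there to second order. So we get two discs if $\beta_c=0$ and an annulus otherwise.

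If almost all $\beta_c$ vanish, the distant holes of $\Sigma_+$ and $\Sigma_-$ are filled by discs. Outside a compact set the normalization then consists of two planar ends, and its genus is finite. Otherwise the connected surfaces $\Sigma_+$ and $\Sigma_-$ are joined by infinitely many disjoint annuli, and the genus is infinite.
\end{proof}

\begin{Lem}\label{smooth}
An immersion $f\in\mathcal C$ is smooth if and only if its handle coefficients decay faster than every power of $|c|$.
\end{Lem}
\begin{proof}
If $q\in H^\sigma$ with $\sigma\ge3$, then $\beta_c-\hat q(c)$ lies in $\ell^2_{\sigma+1}$ by Proposition \ref{reduction}. For smooth $q$ the $\beta_c$ thus decay rapidly. Conversely, if they decay rapidly, then $q\in H^\sigma$ implies $q\in H^{\sigma+1}$, so $q$ is smooth. By elliptic regularity in (\ref{W}) the functions $\psi$, $\varphi$ and $f$ are then smooth.
\end{proof}

\subsection{Closing the Handles}
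Let $\mathcal M$ be an open set of regular immersions on which the potential is defined as a smooth map $q:\mathcal M\to\mathcal H$, or a smooth submanifold of finite codimension in such a set. Let $P_N$ be the projection of $\mathcal H$ to the frequencies $|c|>N$. On a subset of $\mathcal M$ where $q$ is bounded we have, for large $N$, the smooth map
$$B_N(f)=\sum_{|c|>N}\beta_c\,e_c=P_Nq(f)+R_N(q(f)).$$
By Lemma \ref{symmetry} it takes values in $P_N\mathcal H$.

\begin{Pro}\label{closing}
Let $K\subset\mathcal M$ be compact and $\varepsilon>0$. For all large $N$ there is a continuous map $K\times[0,1]\to\mathcal M$, $(f,\tau)\mapsto f_\tau$, with
$$f_0=f,\qquad\|f_\tau-f\|_{H^{s+2}}<\varepsilon,\qquad B_N(f_\tau)=(1-\tau)B_N(f).$$
\end{Pro}
\begin{proof}
Let $g\in K$ and take $Z$ and $A$ from Proposition \ref{free}. Passing to a subspace of finite codimension we may assume that $A$ maps $Z$ into $T_g\mathcal M$. Trigonometric polynomials are dense in $\mathcal H$, so finitely many of them span a complement of $Z$. Let $\Pi$ be the projection to $Z$ along this complement. As soon as $N$ exceeds the frequencies of these polynomials, we have
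$$P_N\,dq_g\,A\Pi v=v\qquad\text{for all }v\in P_N\mathcal H .$$
The operator $A\Pi$ does not depend on $N$. Composing it with the orthogonal projection to $T_f\mathcal M$, we obtain for $f$ near $g$ operators $A(f):\mathcal H\to T_f\mathcal M$ which depend smoothly on $f$. On a neighbourhood of $g$ independent of $N$ they satisfy
\begin{equation}\label{almost}
\|A(f)\|\le C,\qquad\|P_N\,dq_f\,A(f)v-v\|\le\tfrac14\|v\|\quad\text{for }v\in P_N\mathcal H .
\end{equation}
Both conditions are preserved by convex combinations. A finite partition of unity therefore gives a smooth $A(f)$ with (\ref{almost}) on a neighbourhood $\mathcal U$ of $K$, for all large $N$. We may assume that $q$ and $dq$ are bounded on $\mathcal U$. By (\ref{small}) the endomorphism
$$L_N(f)=d(B_N)_f\circ A(f)$$
of $P_N\mathcal H$ then differs from the identity by at most $\frac12$ in norm, for $N$ large.

Consider the ordinary differential equation
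$$\frac{d}{d\tau}f_\tau=-A(f_\tau)\,L_N(f_\tau)^{-1}B_N(f),\qquad f_0=f\in K .$$
Along its solutions $\frac d{d\tau}B_N(f_\tau)=-B_N(f)$, and their speed in $H^{s+2}$ is at most $2C\|B_N(f)\|$. By (\ref{small}) and the compactness of $q(K)$, this bound tends to zero uniformly on $K$ as $N\to\infty$. Since $\mathcal M$ is locally closed in $H^{s+2}$, a small closed neighbourhood of $K$ in $\mathcal M$ is complete and contained in $\mathcal U$. For large $N$ the solutions cannot leave it before $\tau=1$. So they exist on $[0,1]$, depend continuously on $f$ and have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $s\ge3$ and $\varepsilon>0$. By Proposition \ref{generic} there is a regular $g\in\mathcal C$ within distance $\varepsilon$ of $f$ in $H^{s+2}$. We apply Proposition \ref{closing} to $K=\{g\}$ and a neighbourhood $\mathcal M$ of $g$. The resulting conformal immersion $g_1$ is within distance $2\varepsilon$ of $f$ and has $\beta_c=0$ for all $|c|>N$. It is smooth by Lemma \ref{smooth}, and it is of finite type by Lemma \ref{same} and Proposition \ref{criterion}. Letting $s\to\infty$ and $\varepsilon\to0$ proves the first assertion.

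If $f$ is not isothermic, it is regular by Lemma \ref{regular}, and we take $g=f$. If moreover $f$ is not constrained Willmore, it is not a critical point of the Willmore energy on the manifold of regular conformal immersions. The level set of the energy through $f$ is then a hypersurface near $f$, and we use it as $\mathcal M$.
\end{proof}

\begin{Rem}
For a smooth non-isothermic $f$ the proof gives $\|f_1-f\|_{H^{s+2}}\le2C\|B_N(f)\|$. By Lemma \ref{smooth} the error made by closing all handles beyond the frequency $N$ thus decays faster than every power of $N$.
\end{Rem}

\begin{Cor}
Fix $T^2$ and a regular homotopy class of immersions, or an isotopy class of embeddings, of $T^2$ into $S^3$ or into $S^4$ with trivial normal bundle. If the class contains a conformal immersion, then it contains one of finite type. Moreover, the infimum of the Willmore energy over its conformal immersions equals the infimum over those of finite type. In particular, every Riemann surface of genus one has a conformal embedding of finite type into $S^3$.
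\end{Cor}
\begin{proof}
The classes are open and the energy is continuous in the $C^\infty$ topology. Every compact Riemann surface has a smooth conformal embedding into $\R^3$ by Garsia \cite{Ga}.
\end{proof}

In $3$-space the potential is defined globally, and Proposition \ref{closing} applies to arbitrary compact sets of regular immersions.

\begin{The}\label{families}
Let $K$ be a $C^\infty$-compact set of non-isothermic conformal immersions $T^2\to\R^3$, let $k$ be a positive integer and let $\varepsilon>0$. Then there is a homotopy $(f,\tau)\mapsto f_\tau$ of $K$ through smooth conformal immersions, continuous in $C^k$, with $f_0=f$ and $\|f_\tau-f\|_{C^k}<\varepsilon$, such that
\begin{itemize}
\item $f_1$ is of finite type for every $f\in K$,
\item if $f$ is of finite type, then so is $f_\tau$ for every $\tau$.
\end{itemize}
\end{The}
\begin{proof}
Take $s\ge\max(k,3)$ and let $\mathcal M$ be the manifold of all regular immersions. It contains $K$ by Lemma \ref{regular}. The homotopy of Proposition \ref{closing} multiplies all $\beta_c$ with $|c|>N$ by $1-\tau$. The assertions now follow from Lemmas \ref{smooth} and \ref{same} and from Proposition \ref{criterion}.
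\end{proof}

\noindent
In particular, two tori of finite type in $\R^3$ which are joined by a path of non-isothermic conformal immersions are also joined by a $C^k$-continuous path of conformal immersions of finite type. If the first path consists of embeddings, the second can be chosen to consist of embeddings too.

\begin{thebibliography}{99}

\bibitem{B} C. Bohle, \emph{Constrained Willmore tori in the $4$-sphere}, J. Differential Geom. \textbf{86} (2010).

\bibitem{BLPP} C. Bohle, K. Leschke, F. Pedit and U. Pinkall, \emph{Conformal maps from a $2$-torus to the $4$-sphere}, J. Reine Angew. Math. \textbf{671} (2012).

\bibitem{BoPP} C. Bohle, F. Pedit and U. Pinkall, \emph{The spectral curve of a quaternionic holomorphic line bundle over a $2$-torus}, Manuscripta Math. \textbf{130} (2009).

\bibitem{BoPetP} C. Bohle, G. P. Peters and U. Pinkall, \emph{Constrained Willmore surfaces}, Calc. Var. Partial Differential Equations \textbf{32} (2008).

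\bibitem{BuFLPP} F. Burstall, D. Ferus, K. Leschke, F. Pedit and U. Pinkall, \emph{Conformal geometry of surfaces in $S^4$ and quaternions}, Lecture Notes in Math. 1772, Springer, 2002.

\bibitem{DM} P. Djakov and B. Mityagin, \emph{Instability zones of periodic $1$-dimensional Schr\"odinger and Dirac operators}, Russian Math. Surveys \textbf{61} (2006).

\bibitem{Ga} A. M. Garsia, \emph{An imbedding of closed Riemann surfaces in Euclidean space}, Comment. Math. Helv. \textbf{35} (1961).

\bibitem{Gr} P. G. Grinevich, \emph{Approximation theorem for the self-focusing nonlinear Schr\"odinger equation and for the periodic curves in $\R^3$}, Phys. D \textbf{152/153} (2001).

\bibitem{GS} P. G. Grinevich and M. U. Schmidt, \emph{Conformal invariant functionals of immersions of tori into $\R^3$}, J. Geom. Phys. \textbf{26} (1998).

\bibitem{H} L. Heller, \emph{Equivariant constrained Willmore tori in the $3$-sphere}, Math. Z. \textbf{278} (2014).

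\bibitem{Hi} N. J. Hitchin, \emph{Harmonic maps from a $2$-torus to the $3$-sphere}, J. Differential Geom. \textbf{31} (1990).

\bibitem{KM} T. Kappeler and B. Mityagin, \emph{Estimates for periodic and Dirichlet eigenvalues of the Schr\"odinger operator}, SIAM J. Math. Anal. \textbf{33} (2001).

\bibitem{KK} S. Klein and M. Kilian, \emph{On closed finite gap curves in spaceforms I}, SIGMA \textbf{16} (2020).

\bibitem{Kr} I. M. Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys \textbf{44} (1989).

\bibitem{KS} E. Kuwert and R. Sch\"atzle, \emph{Minimizers of the Willmore functional under fixed conformal class}, J. Differential Geom. \textbf{93} (2013).

\bibitem{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989).

\bibitem{Po} J. P\"oschel, \emph{Hill's potentials in weighted Sobolev spaces and their spectral gaps}, Math. Ann. \textbf{349} (2011).

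\bibitem{S} M. U. Schmidt, \emph{A proof of the Willmore conjecture}, arXiv:math/0203224.

\bibitem{T1} I. A. Taimanov, \emph{Dirac operators and conformal invariants of tori in $3$-space}, arXiv:math/0005223.

\bibitem{T2} I. A. Taimanov, \emph{Two-dimensional Dirac operator and the theory of surfaces}, Russian Math. Surveys \textbf{61} (2006).

\end{thebibliography}

\end{document}
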